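\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}
\title[The Hikita-Nakajima conjecture]
{The Hikita-Nakajima conjecture for arbitrary quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the equivariant cohomology ring of a Nakajima quiver variety
is isomorphic to the $B$-algebra of the corresponding quantized Coulomb branch.
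The quiver, the dimension vectors and the generic stability condition are
arbitrary. The Coulomb branch algebra acts on its Gelfand-Zeitlin subalgebra
$\Gamma$ by divided difference operators, and this action yields a normal form
for its elements. A functional on $\Gamma$ bounds the $B$-algebra from below, and
a shuffle product bounds it from above. Setting all parameters to zero gives
Hikita's conjecture for every quiver gauge theory.
\end{abstract}

\maketitle

\section{Introduction and description of the results}\label{s1}

All algebras and varieties below are complex. A finite quiver with two
dimension vectors gives rise to two varieties: the Nakajima quiver variety $\fM$,
see \cite{Na1,Na2}, and the Coulomb branch $\fM_C$, see \cite{BFN1,BFN2}.
The stability condition $\theta$ used to construct $\fM$ also defines an action
of $\mathbb{C}^*$ on $\fM_C$. {\em Hikita's conjecture} predicts that
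$H^*(\fM)$ is the ring of functions on the fixed point scheme of this action.
Nakajima proposed a refinement. The ring $\mathbb{C}[\fM_C]$ has a deformed
quantization $A=\bigoplus_n A^n$, graded by $\theta$, and the
{\em Hikita-Nakajima conjecture} states that
\begin{displaymath}
H^*_T(\fM)\;\cong\; B:=A^0\Big/\sum_{n>0}A^nA^{-n}.
\end{displaymath}
The equivariant parameters on the left correspond to the deformation and
quantization parameters on the right. The algebra $B$ controls highest weight
modules over $A$.

The first conjecture goes back to \cite{Hi}, which treats Hilbert schemes of
points in the plane, hypertoric varieties and Spaltenstein varieties of type $A$.
The second one is recorded in \cite[Section~8]{KTWWY1}, see also the survey
\cite{Ka}. For quivers of finite Dynkin type, versions of the conjectures are
proved in \cite{KTWWY1,DK}, and the characters of $B$ are described in
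\cite{KTWWY2}. The Jordan quiver is treated in \cite{KS}. Outside of quiver
gauge theories the analogous statement can fail, see \cite{HKM}. As far as we
know, both conjectures were open for a general quiver.

In this paper we prove both of them for all quivers, with loops and
multiple arrows allowed, see Theorem~\ref{main} and Corollary~\ref{hikita}.
Our starting point is an idea of Early, Mazorchuk and Vishnyakova \cite{EMV}.
They showed that the poles in the Gelfand-Zeitlin formulae cancel on the ring
$\Gamma$ of invariant polynomials, rewrote these formulae using divided
differences, and used functionals on $\Gamma$ to show that modules with a
prescribed character exist. This was axiomatized in \cite{Har} and applied to
Coulomb branches in \cite{Web}.

The argument is organized as follows. Section~\ref{s2} fixes notation and states
the results that we quote. In Section~\ref{s3} we use the action of $A$ on
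$\Gamma$ to bound the denominators of leading coefficients. This gives a normal
form in $A$ and shows that $B$ is a quotient of $\Gamma$. A straightening
argument reduces the relations of $B$ to products of two generators. Such
relations are annihilated by integration over $\fM$, which replaces the
evaluation functionals of \cite{EMV}. Hence $B$ surjects onto $H^*_T(\fM)$.

The opposite bound is proved in Section~\ref{s4}. Compositions of our operators
are encoded by a shuffle algebra $\cH$ and an $\cH$-module $\cF$. The bound on
denominators relates their Hilbert series to the denominator and the numerator
of Hausel's formula for the Betti numbers of $\fM$. We deduce that $\cF$ is free
over $\cH$, with a basis indexed by a basis of the cohomology of quiver
varieties, and that this basis spans $B$.

Several tools in Section~\ref{s4} are borrowed. Homomorphisms from shuffle
algebras to difference operators appear in \cite{FT}. Filtrations by
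specialization to strings are used in \cite{FHHSY,Ne}. Our proof of linear
independence is an algebraic form of the Harder-Narasimhan argument for framed
Hall modules, cf. \cite{KoSo,Fr}, and \cite{Da,SV} for quiver varieties. The
algebra $\cH$ should be compared with the loop-nilpotent Hall algebra of
\cite{JN}, which is also related there to Coulomb branches. We claim no novelty
for $\cH$ or for its map to $A$, and we prove all of their properties that we
need.

\section{Coulomb branch algebras and quiver varieties}\label{s2}

\subsection{Setup}\label{s2.1}

Fix a finite quiver with vertex set $I$. An arrow $h$ has source $h'$ and target
$h''$. Fix $v,w\in\mathbb{N}^I$, where $0\in\mathbb{N}$. Let $R$ be the
polynomial ring in a variable $\hbar$, one variable $m_h$ for each arrow, and
variables $z_{i,r}$, where $i\in I$ and $1\leq r\leq w_i$.

Put $\Omega_i=\{(i,r):1\leq r\leq v_i\}$ and $\Omega=\coprod_i\Omega_i$. Elements
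of $\Omega_i$ have {\em colour} $i$. We fix an order on $I$, and order $\Omega$
and then $\mathbb{Z}^{\Omega}$ lexicographically. The group $W=\prod_iS_{v_i}$
acts on $\Lambda=R[x_a:a\in\Omega]$, and we set $\Gamma=\Gamma_v=\Lambda^W$. All
variables have degree one.

A {\em root} is a form $\alpha=x_a-x_b$, where $a\neq b$ have the same colour.
Let $\Xi$ be the family of linear forms
\begin{displaymath}
x_b-x_a+m_h\quad(a\in\Omega_{h'},\ b\in\Omega_{h''}),\qquad
x_a-z_{i,r}\quad(a\in\Omega_i,\ 1\leq r\leq w_i).
\end{displaymath}
Elements $\lambda\in\mathbb{Z}^{\Omega}$ are called {\em coweights}. We call
$\lambda$ {\em dominant} if it is weakly decreasing on each $\Omega_i$, and we
write $W_\lambda$ for its stabilizer. Let $|\lambda|\in\mathbb{Z}^I$ be the
vector of sums of the entries of each colour. Let $\varphi^{\lambda}$ be the
$R$-algebra automorphism $x_a\mapsto x_a+\hbar\lambda_a$. For a linear form
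$\chi$, define $\chi(\lambda)$ by $\varphi^\lambda(\chi)=\chi+\chi(\lambda)\hbar$.
Set
\begin{displaymath}
e_\lambda=\prod_{\chi\in\Xi}\ \prod_{\chi(\lambda)\leq k<0}(\chi+k\hbar),\qquad
q_\lambda=\prod_{\alpha}\ \prod_{0\leq k<\alpha(\lambda)}(\alpha+k\hbar),\qquad
\ell_\lambda=\frac{e_\lambda}{q_\lambda}.
\end{displaymath}
Considering one linear form at a time, we see that
\begin{equation}\label{eq1}
e_\lambda\,\varphi^\lambda(e_\mu)\in\Lambda e_{\lambda+\mu}.
\end{equation}
If no root and no element of $\Xi$ takes values of strictly opposite signs on
$\lambda$ and $\mu$, then, in the same way,
\begin{equation}\label{eq2}
\ell_\lambda\,\varphi^\lambda(\ell_\mu)=\ell_{\lambda+\mu}.
\end{equation}

\subsection{Definition}\label{s2.2}

We consider finite sums $u=\sum_\lambda u_\lambda\varphi^\lambda$, with
$u_\lambda\in\operatorname{Frac}\Lambda$, as operators on
$\operatorname{Frac}\Lambda$. The {\em support} of $u$ is the set of $\lambda$
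such that $u_\lambda\neq0$.

For $S\subset\Omega$, let $\varepsilon_S$ be its indicator function, and put
$\one=\varepsilon_\Omega$. The coweights $\pm\varepsilon_S$, where
$S\neq\varnothing$, are called {\em elementary}. For a dominant elementary
$\lambda$ and $f\in\Lambda^{W_\lambda}$, define
\begin{displaymath}
E_\lambda(f)=\sum_{\sigma\in W/W_\lambda}\sigma(f\ell_\lambda)\,\varphi^{\sigma\lambda}.
\end{displaymath}
For fixed $\lambda$, these operators form a $\Gamma$-bimodule $\cE_\lambda$. Let
$A$ be the algebra generated by $\Gamma$ and all $\cE_\lambda$. For a quiver of
type $A$ and a one-element set $S$, we recover the Gelfand-Zeitlin formulae of
\cite{EMV}, up to signs and shifts of variables.

The algebra $A$ is the {\em quantized Coulomb branch algebra} of the quiver,
with flavour parameters $m_h$ and $z_{i,r}$. Indeed, the latter algebra embeds
into difference operators and is generated by the dressed minuscule monopole
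operators $E_\lambda(f)$, see \cite[Sections~5 and~6]{BFN1},
\cite[Appendix~A]{BFN2} and \cite[Section~3]{Wee}. Other customary
normalizations differ by shifting the flavour parameters by multiples of
$\hbar/2$. In particular, if $R_+\subset R$ is the ideal generated by the
variables, then $A/R_+A$ is the commutative algebra $\mathbb{C}[\fM_C]$.

\subsection{The algebra $B$}\label{s2.3}

Fix $\theta\in\mathbb{Z}^I$ which is {\em generic}, meaning that
$\theta\cdot d\neq0$ for all non-zero $d\in\mathbb{N}^I$ with $d\leq v$. An
example is $\theta_0=(1,\dots,1)$. Put $\theta(\lambda)=\theta\cdot|\lambda|$.
Every elementary coweight is {\em positive} or {\em negative}, according to the
sign of $\theta(\lambda)$. Let $A^n$ consist of the elements of $A$ supported on
$\{\lambda:\theta(\lambda)=n\}$. This is a grading of $A$. Define
\begin{displaymath}
\mathfrak{b}=\sum_{n>0}A^nA^{-n},\qquad B=B_\theta=A^0/\mathfrak{b}.
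\end{displaymath}
The opposite order of the factors corresponds to replacing $\theta$ by $-\theta$.

\subsection{Quiver varieties}\label{s2.4}

Let $V_i=\mathbb{C}^{v_i}$, $G=\prod_iGL(V_i)$ and
\begin{displaymath}
N=\bigoplus_h\operatorname{Hom}(V_{h'},V_{h''})\oplus
\bigoplus_i\operatorname{Hom}(\mathbb{C}^{w_i},V_i).
\end{displaymath}
Let $T$ be the torus whose character lattice has the variables of $R$ as a
basis. Then $H^*_{G\times T}(\mathrm{pt})=\Gamma$, with degrees doubled. The group
$G\times T$ acts on $N\oplus N^*$ with weights $\chi$ on $N$ and $\hbar-\chi$ on
$N^*$, where $\chi\in\Xi$. The moment map takes values in $\mathfrak{g}^*$
twisted by $\hbar$. The product of the weights of this space is
\begin{displaymath}
\Delta=\Delta_v=\prod_i\prod_{a,b\in\Omega_i}(x_a-x_b+\hbar).
\end{displaymath}

A point of $N\oplus N^*$ is {\em $\theta$-stable} if there is no positive
elementary $\lambda$ for which its $G$-orbit meets the sum
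$(N\oplus N^*)_{\lambda\leq0}$ of the weight spaces that are non-positive on
$\lambda$. This is the usual condition on subrepresentations. For $\theta_0$, it
says that the framing generates $\bigoplus_iV_i$.

We use the following standard facts, see \cite{Na1,Na2}, whose proofs are
unaffected by loops. The group $G$ acts freely on the stable locus. The
quotient $\fY$ is smooth, and is projective over the affine quotient of
$N\oplus N^*$. The moment map defines a section of a vector bundle on $\fY$ which
is transversal to the zero section. Its zero locus is the {\em quiver variety}
$\fM=\fM_\theta(v,w)$, which may be empty. The diffeomorphism type of $\fM$ does
not depend on the generic $\theta$.

By the main theorem of \cite{MN}, the ring $H^*(\fM)$ is generated by the Chern
classes of the tautological bundles $V_i$. Hence the odd cohomology vanishes,
$H^*_T(\fM)$ is a free $R$-module with $H_T^*(\fM)/R_+H^*_T(\fM)=H^*(\fM)$, and
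the {\em Kirwan map}
\begin{displaymath}
\kappa:\Gamma\to H^*_T(\fM)
\end{displaymath}
is surjective.

\subsection{Betti numbers}\label{s2.5}

For partitions $\mu$ and $\nu$, let $n(\mu,\nu)=\sum_{r,s}\min(\mu_r,\nu_s)$.
Let $\len(\mu)$ be the number of non-zero parts of $\mu$, and
$\operatorname{mult}_k(\mu)$ the number of parts equal to $k$. For a tuple
$\lambda=(\lambda^i)_{i\in I}$ of partitions, put
\begin{displaymath}
\delta(\lambda)=\sum_in(\lambda^i,\lambda^i)-\sum_hn(\lambda^{h'},\lambda^{h''}),
\qquad
p_\lambda(t)=\prod_{i\in I}\prod_{k\geq1}
\prod_{j=1}^{\operatorname{mult}_k(\lambda^i)}\frac{1}{1-t^j}.
\end{displaymath}
In the variables $t$ and $y=(y_i)_{i\in I}$, define
\begin{displaymath}
\Theta_w=\sum_\lambda y^{|\lambda|}\,
t^{\delta(\lambda)-\sum_iw_i\len(\lambda^i)}\,p_\lambda(t).
\end{displaymath}
Finally, set $\mathsf{a}(d)=\sum_hd_{h'}d_{h''}$. Hausel's formula, see
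\cite{Ha1,Ha2,Wy}, reads
\begin{equation}\label{hausel}
\sum_{v\in\mathbb{N}^I}y^v\,t^{v\cdot v-\mathsf{a}(v)-w\cdot v}
\sum_k\dim H^{2k}(\fM_{\theta_0}(v,w))\,t^k=\frac{\Theta_w}{\Theta_0}.
\end{equation}

\section{Action of $A$ on $\Gamma$ and its consequences}\label{s3}

\subsection{Action on invariant polynomials}\label{s3.1}

For an elementary $\lambda$, consider the divided difference operator
\begin{displaymath}
\partial_\lambda(f)=\sum_{\sigma\in W/W_\lambda}\sigma(f/q_\lambda),
\qquad f\in\Lambda^{W_\lambda}.
\end{displaymath}
The next statement is proved in the same way as \cite[Proposition~1]{EMV}.

\begin{proposition}\label{invpol}
The operator $\partial_\lambda$ takes values in $\Gamma$, and $A$ preserves
$\Gamma$.
\end{proposition}

\begin{proof}
Multiplying the invariant function $\partial_\lambda(f)$ by the product of the
roots $x_a-x_b$ with $a<b$ gives an alternating polynomial. Such a polynomial is
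divisible by that product, which proves the first claim. The second one follows
from $E_\lambda(f)(\gamma)=\partial_\lambda(fe_\lambda\varphi^\lambda(\gamma))$,
for $\gamma\in\Gamma$.
\end{proof}

\begin{lemma}\label{leading}
Let $0\neq u\in A$ and let $\lambda$ be the lexicographically largest element of
its support. Then $\lambda$ is dominant and
$u_\lambda\in\Lambda^{W_\lambda}\ell_\lambda$.
\end{lemma}

\begin{proof}
We have $u_{\sigma\mu}=\sigma(u_\mu)$ for $\sigma\in W$. Hence $\lambda$ is
dominant and $u_\lambda/\ell_\lambda$ is $W_\lambda$-invariant. Let $\Lambda'$ be
the localization of $\Lambda$ at all $\alpha+k\hbar$, where $\alpha$ is a root and
$k\in\mathbb{Z}$. By \eqref{eq1}, we have $u_\lambda\in\Lambda'e_\lambda$. Each
factor of $e_\lambda$ involves a flavour parameter and so is coprime to all
$\alpha+k\hbar$. It therefore suffices to show that $q_\lambda u_\lambda\in\Lambda$.

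Let $\pi=\sum_ax_a^2$. Write $\prod_\mu(t-\varphi^\mu(\pi))=\sum_kg_kt^k$, where
$\mu$ runs over the elements of the support other than $\lambda$. By
Proposition~\ref{invpol},
\begin{equation}\label{eq3}
u_\lambda\prod_\mu\big(\varphi^\lambda(\pi)-\varphi^\mu(\pi)\big)
=\sum_kg_k\,u(\pi^k)\in\Lambda.
\end{equation}
The factor indexed by $\mu$ is $\hbar$ times the non-zero linear form
\begin{displaymath}
\sum_a(\lambda_a-\mu_a)\big(2x_a+\hbar(\lambda_a+\mu_a)\big).
\end{displaymath}
This form is invertible in $\Lambda'$ only if
$\lambda-\mu=k(\varepsilon_{\{a\}}-\varepsilon_{\{b\}})$, for some $k>0$ and some
$a\neq b$ of the same colour. It is then proportional to
$x_a-x_b+(\lambda_a-\lambda_b-k)\hbar$. As $\mu<\lambda$, we have $a<b$. Swapping
the entries of $\mu$ at $a$ and $b$ gives another element of the support, so
$\lambda_b+k\leq\lambda_a$. Thus the form divides $q_\lambda$. Different $\mu$ of
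this kind give non-proportional forms. By \eqref{eq3}, the denominator of
$u_\lambda$ divides $q_\lambda$.
\end{proof}

\subsection{Standard elements}\label{s3.2}

Every coweight can be written as
\begin{displaymath}
\lambda=\sum_{k\geq1}\varepsilon_{\{a\,:\,\lambda_a\geq k\}}
+\sum_{k\geq1}\big(-\varepsilon_{\{a\,:\,\lambda_a\leq -k\}}\big).
\end{displaymath}
The non-zero summands, counted with multiplicity, are the {\em levels} of
$\lambda$. A family of elementary coweights $\pm\varepsilon_{S_k}$ is
{\em compatible} if it is the family of levels of its sum. Equivalently, sets
with equal signs are nested and sets with opposite signs are disjoint. In
particular, compatibility can be checked on pairs.

Define the {\em height} by $\hgt(\pm\varepsilon_S)=(\#S,-(\#S)^2)\in\mathbb{Z}^2$,
and let $\hgt(\lambda)$ be the sum of the heights of the levels of $\lambda$. We
compare heights lexicographically. Sums of heights of elementary coweights form a
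well-ordered set, and only finitely many coweights have height below a given one.

\begin{lemma}\label{height}
If $\lambda=\lambda_1+\dots+\lambda_p$ with all $\lambda_k$ elementary, then
$\hgt(\lambda)\leq\sum_k\hgt(\lambda_k)$. Equality holds if and only if the
$\lambda_k$ are compatible.
\end{lemma}

\begin{proof}
Let $\lambda_k=\pm\varepsilon_{S_k}$. The first coordinate of $\hgt(\lambda)$ is
at most $\sum_k\#S_k$, with equality exactly when sets with opposite signs are
disjoint. Assume this, and put $K_a=\{k:a\in S_k\}$. Then
\begin{displaymath}
\sum_k(\#S_k)^2=\sum_{a,b}\#(K_a\cap K_b)
\leq\sum_{\lambda_a\lambda_b>0}\min(\#K_a,\#K_b).
\end{displaymath}
The right hand side depends only on $\lambda$. Equality holds exactly when sets
with equal signs are nested.
\end{proof}

Let $\lambda$ be dominant. Attach to a level $\varepsilon_S$ the set $S$, and to a
level $-\varepsilon_S$ the set $\Omega\setminus S$. These sets form a chain. For
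a level $\beta$, the ring $\Lambda^{W_\beta}$ is the universal $\Gamma$-algebra
over which each polynomial $\prod_{a\in\Omega_i}(t-x_a)$ has a chosen monic
divisor, of the degree prescribed by the attached set. Similarly,
$\Lambda^{W_\lambda}$ is the universal $\Gamma$-algebra with a chain of such
divisors. Divisibility is a condition on pairs, so we have the following.

\begin{enumerate}[$(\ast)$]
\item The ring $\Lambda^{W_\lambda}$ is the quotient of the tensor product over
$\Gamma$ of the rings $\Lambda^{W_\beta}$, taken over the levels $\beta$ of
$\lambda$, by relations each of which involves only two tensor factors.
\end{enumerate}

A {\em word} of type $(\lambda_1,\dots,\lambda_p)$, where $p\geq1$ and the
$\lambda_k$ are dominant and elementary, is a product $u_1\cdots u_p$ with
$u_k\in\cE_{\lambda_k}$. Its {\em height} is $\sum_k\hgt(\lambda_k)$.

\begin{lemma}\label{words}
Consider words of type $(\lambda_1,\dots,\lambda_p)$ and height $H$, and put
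$\lambda=\sum_k\lambda_k$.
\begin{enumerate}[(a)]
\item If the type is not compatible, then these words are supported in heights
less than $H$.
\item If the type is compatible, then they are supported on $W\lambda$ and on
coweights $\mu<\lambda$ of height less than $H$. Their coefficients at $\lambda$
span $\Lambda^{W_\lambda}\ell_\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
The support consists of sums $\sum_k\sigma_k\lambda_k\leq\lambda$, where
$\sigma_k\in W$. By Lemma~\ref{height}, such a sum has height $H$ only if its
levels are the $\sigma_k\lambda_k$. In that case its dominant conjugate has levels
$\lambda_k$. This proves the claims about supports.

In the compatible case, by \eqref{eq2}, the coefficient of
$E_{\lambda_1}(f_1)\cdots E_{\lambda_p}(f_p)$ at $\lambda$ is
\begin{equation}\label{eq4}
\ell_\lambda\prod_k\varphi^{\lambda_1+\dots+\lambda_{k-1}}(f_k).
\end{equation}
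By $(\ast)$, the products over $k$ span $\Lambda^{W_\lambda}$ modulo $\hbar$. By
induction on the degree, they span $\Lambda^{W_\lambda}$.
\end{proof}

Fix a total order on the dominant elementary coweights in which the positive ones
come first. For a dominant $\lambda\neq0$, let $\cE_\lambda$ be the span of the
words whose type is the list of levels of $\lambda$, in this order. Since
$\Lambda^{W_\lambda}$ is free over $R$, Lemma~\ref{words} allows us to choose an
$R$-submodule $\cE^{\mathrm{st}}_\lambda\subset\cE_\lambda$ which
$u\mapsto u_\lambda$ maps bijectively onto $\Lambda^{W_\lambda}\ell_\lambda$. Put
$\cE_0=\cE_0^{\mathrm{st}}=\Gamma$.

\begin{proposition}\label{normal}
We have $A=\bigoplus_\lambda\cE^{\mathrm{st}}_\lambda$, where $\lambda$ runs over
the dominant coweights. If $u\in A$ is supported in heights less than $H$, or on
coweights with at most two levels, then only $\lambda$ with the same property
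occur in the decomposition of $u$.
\end{proposition}

\begin{proof}
Comparing leading terms shows that the sum is direct. Each of the two properties
defines a finite set of coweights, and this set contains the support of
$\cE_\lambda$ whenever it contains $\lambda$. By Lemma~\ref{leading}, we can cancel
the leading term of $u$ by an element of some $\cE^{\mathrm{st}}_\lambda$. After
finitely many such steps we reach zero.
\end{proof}

Call a word {\em mixed} if it has degree zero and some initial segment of it has
positive degree. The ideal $\mathfrak{b}$ is spanned by the mixed words. If
$\lambda\neq0$ and $\theta(\lambda)=0$, then $\cE_\lambda$ is spanned by mixed
words. Let $K$ be the sum of the corresponding $\cE^{\mathrm{st}}_\lambda$. Then
\begin{equation}\label{eq5}
A^0=\Gamma\oplus K,\qquad K\subset\mathfrak{b},\qquad
B=\Gamma/(\Gamma\cap\mathfrak{b}).
\end{equation}

\subsection{A functional on $\Gamma$}\label{s3.3}

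For an elementary $\lambda$, let $P_\lambda$ be the product of the weights of
$N\oplus N^*$ that are positive on $\lambda$. Let $J=J_v$ be the ideal of $\Gamma$
spanned by all $\partial_\lambda(fP_\lambda)$, where $\lambda$ is a positive
elementary coweight and $f\in\Lambda^{W_\lambda}$.

\begin{proposition}\label{functional}
If $\gamma\in\Gamma$ and $\gamma\Delta\in J$, then $\kappa(\gamma)=0$.
\end{proposition}

\begin{proof}
The cocharacter of $T$ given by $\hbar=2$, $m_h=1$ and $z_{i,r}=-1$ acts on
$N\oplus N^*$ by scaling. Hence $\fY^T$ and $\fM^T$ are projective. The
localization formula thus defines integrals over $\fY$ and $\fM$, with values in
$\operatorname{Frac}R$. Let $\tau:\Gamma\to\operatorname{Frac}R$ be integration
over $\fY$.

Let $\lambda$ be positive and elementary. Consider the bundle over $\fY$ whose
fibre is the quotient of $G$ by the parabolic subgroup with roots $\alpha$
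satisfying $\alpha(\lambda)\leq0$. The pushforward along this bundle is
$\partial_\lambda$. On its total space, $P_\lambda$ is the Euler class of the vector
bundle associated with $(N\oplus N^*)/(N\oplus N^*)_{\lambda\leq0}$. By stability,
the tautological section of this vector bundle vanishes nowhere. Therefore
$\tau(J)=0$.

The class of $\fM$ in $\fY$ is $\Delta$. So, for all $\gamma'\in\Gamma$,
\begin{displaymath}
\int_{\fM}\kappa(\gamma)\kappa(\gamma')=\tau(\gamma\gamma'\Delta)=0.
\end{displaymath}
By localization and Poincar\'e duality on $\fM^T$, the integration pairing on
$H^*_T(\fM)\otimes_R\operatorname{Frac}R$ is non-degenerate. As $\kappa$ is
surjective and $H^*_T(\fM)$ is free over $R$, we obtain $\kappa(\gamma)=0$.
\end{proof}

\begin{lemma}\label{zeromode}
If $u$ is a mixed word of length two, then its coefficient $u_0$ at $\varphi^0$
satisfies $u_0\Delta\in J$.
\end{lemma}

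\begin{proof}
Let $u$ have type $(\beta,\beta')$, so that $\beta$ is positive. We have $u_0=0$
unless $-\beta\in W\beta'$. In that case, for some $f\in\Lambda^{W_\beta}$,
\begin{displaymath}
u_0=\sum_{\sigma\in W/W_\beta}\sigma\big(f\,\ell_\beta\,\varphi^\beta(\ell_{-\beta})\big).
\end{displaymath}
Directly from the definitions,
\begin{displaymath}
\ell_\beta\,\varphi^\beta(\ell_{-\beta})
=\pm\frac{P_\beta}{q_\beta\prod_{\alpha(\beta)=1}(\alpha+\hbar)}.
\end{displaymath}
The last product divides $\Delta$, and the quotient is $W_\beta$-invariant.
\end{proof}

\subsection{Reduction to words of length two}\label{s3.4}

\begin{proposition}\label{lower}
We have $\Gamma\cap\mathfrak{b}\subset\ker\kappa$. Thus $\kappa$ induces a
surjection $B\to H^*_T(\fM)$.
\end{proposition}

\begin{proof}
By \eqref{eq5}, it suffices to show that every mixed word lies in
$\ker\kappa\oplus K$. We use induction on its height $H$. Let $L$ be the span of
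the mixed words of smaller height, so that $L\subset\ker\kappa\oplus K$.

{\bf Step~1.} Write our word as $uu'$, where $u$ is an initial segment of positive
degree. Suppose that we add to $u$ an element of the same degree which is
supported in heights less than that of $u$. By Proposition~\ref{normal}, this
changes $uu'$ by an element of $L$. By Lemma~\ref{words}, it follows that
$uu'\in L$ if the type of $u$ is not compatible. If it is compatible, then, modulo
$L$, we may replace $u$ by a sum of words of any permuted type. The same applies
to $u'$.

First we move a positive factor of $u$ to the front. Next we cut the word after
this factor and sort the remaining factors, positive ones first. Finally we cut
after the last positive factor. This reduces the problem to showing that
\begin{equation}\label{eq6}
\cE_\mu\cE_\nu\subset\ker\kappa\oplus K,
\end{equation}
where all levels of $\mu\neq0$ are positive, all levels of $\nu$ are negative,
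$\theta(\mu+\nu)=0$ and $\hgt(\mu)+\hgt(\nu)=H$.

Put $C_{\mu,\nu}=\Lambda^{W_\mu}\otimes_\Gamma\Lambda^{W_\nu}$. Given
$f\in\Lambda^{W_\mu}$ and $g\in\Lambda^{W_\nu}$, choose $u\in\cE_\mu$ with term
$\ell_\mu\circ\varphi^\mu\circ f$ at $\mu$, and $u'\in\cE_\nu$ with term
$g\ell_\nu\circ\varphi^\nu$ at $\nu$. By the above, $f\otimes g\mapsto uu'$ defines
a surjective linear map
\begin{displaymath}
\rho:C_{\mu,\nu}\to(\cE_\mu\cE_\nu+L)/L.
\end{displaymath}

{\bf Step~2.} Let $\beta$ be a level of $\mu$ and $\beta'$ a level of $\nu$. If
they are compatible, let $\mathfrak{k}_{\beta,\beta'}$ be the kernel of the
multiplication map $C_{\beta,\beta'}\to\Lambda^{W_{\beta+\beta'}}$. Otherwise, put
$\mathfrak{k}_{\beta,\beta'}=C_{\beta,\beta'}$. We claim that
\begin{equation}\label{eq7}
\rho(C_{\mu,\nu}\,\mathfrak{k}_{\beta,\beta'})\subset(\ker\kappa\oplus K)/L.
\end{equation}
An element $\xi\in\mathfrak{k}_{\beta,\beta'}$ determines, as in Step~1, an element
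$\overline{\xi}\in\cE_\beta\cE_{\beta'}$. By Lemma~\ref{words} and \eqref{eq2}, it
is supported in heights less than $\hgt(\beta)+\hgt(\beta')$. Apply
Lemma~\ref{words}(b) to $\mu$ with $\beta$ placed last, and to $\nu$ with $\beta'$
placed first. It shows that the left hand side of \eqref{eq7} is spanned by the
classes of the elements
\begin{displaymath}
u\,\overline{\xi}\,u',\qquad u\in\cE_{\mu-\beta},\quad
\xi\in\mathfrak{k}_{\beta,\beta'},\quad u'\in\cE_{\nu-\beta'}.
\end{displaymath}
Decompose $\overline{\xi}$ using Proposition~\ref{normal}. If $\mu\neq\beta$, then
$u$ has positive degree. If $\nu\neq\beta'$, then $u'$ has negative degree. In
either case $u\overline{\xi}u'$ becomes a sum of mixed words of height less than
$H$, and so lies in $L$.

There remains the case $\mu=\beta$ and $\nu=\beta'$, in which we may take $u=u'=1$.
Write $\overline{\xi}=\gamma+\eta$, with $\gamma\in\Gamma$ and $\eta\in K$. A sum of
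two elementary coweights has at most two levels, and a coweight with one level has
non-zero degree. By Proposition~\ref{normal}, the element $\eta$ is thus a sum of
mixed words of length two, and so is $\gamma=\overline{\xi}-\eta$.
Lemma~\ref{zeromode} gives $\gamma\Delta\in J$, and Proposition~\ref{functional}
gives $\gamma\in\ker\kappa$. This proves \eqref{eq7}.

{\bf Step~3.} If some pair $(\beta,\beta')$ is not compatible, then \eqref{eq7} is
the same as \eqref{eq6}. Otherwise, the levels of $\mu+\nu$ are those of $\mu$
together with those of $\nu$, and $\cE_\mu\cE_\nu=\cE_{\mu+\nu}$. By $(\ast)$, the
$\mathfrak{k}_{\beta,\beta'}$ generate the kernel of the multiplication map
$C_{\mu,\nu}\to\Lambda^{W_{\mu+\nu}}$. Hence, by \eqref{eq7}, every element of
$\cE_{\mu+\nu}$ with zero coefficient at $\mu+\nu$ lies in $\ker\kappa\oplus K$.
These elements form a complement to $\cE^{\mathrm{st}}_{\mu+\nu}\subset K$ in
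$\cE_{\mu+\nu}$, and \eqref{eq6} follows.
\end{proof}

\section{Shuffle products and the Hikita-Nakajima conjecture}\label{s4}

Until Subsection~\ref{s4.5} we take $\theta=\theta_0$, we keep $w$ fixed and we
allow $v$ to vary.

\subsection{Shuffle products}\label{s4.1}

A {\em family} $Z$ of size $d\in\mathbb{N}^I$ consists of $d_i$ linear forms of
colour $i$, for each $i$. We write $Z_i$ for its part of colour $i$. Elements of
$\Gamma_d$ can be evaluated at $Z$. We denote by $\bx$ the family of all $x_a$, and
by $\bx_S$ its part indexed by $S\subset\Omega$. For $s\in R$, put
\begin{displaymath}
[Z_i,Z'_j]_s=\prod_{\xi\in Z_i,\ \xi'\in Z'_j}(\xi-\xi'+s),\qquad
\langle Z,Z'\rangle_s=\prod_i[Z_i,Z'_i]_s.
\end{displaymath}
Further, put $U(Z)=\prod_i\prod_{\xi\in Z_i}\prod_r(\xi-z_{i,r})$ and
\begin{displaymath}
\zeta(Z,Z')=\frac{\langle Z,Z'\rangle_{-\hbar}}{\langle Z,Z'\rangle_0}
\prod_h[Z'_{h'},Z_{h''}]_{-m_h}\,[Z_{h'},Z'_{h''}]_{\hbar-m_h}.
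\end{displaymath}
Comparing with Subsection~\ref{s3.3}, for $S\neq\varnothing$ we have
\begin{equation}\label{eq8}
U(\bx_S)\,\zeta(\bx_S,\bx_{\Omega\setminus S})
=\pm\langle\bx_S,\bx_{\Omega\setminus S}\rangle_{-\hbar}\,
\frac{P_{\varepsilon_S}}{q_{\varepsilon_S}}.
\end{equation}
For $F\in\Gamma_d$ and $F'\in\Gamma_{d'}$, define
\begin{displaymath}
F*F'=\sum_{Z\sqcup Z'}F(Z)F'(Z')\zeta(Z,Z'),\qquad F\bullet F'=(FU)*F'.
\end{displaymath}
The sum runs over all decompositions of the variables of $\Gamma_{d+d'}$ into
families of sizes $d$ and $d'$. It lies in $\Gamma_{d+d'}$ by
Proposition~\ref{invpol}. Since $\zeta$ and $U$ are multiplicative in each argument,
$*$ is an associative product on $\bigoplus_d\Gamma_d$, and $\bullet$ is a left
action of this algebra on the same space.

Let $\cH=\bigoplus_d\cH_d$ be the subalgebra generated by all $\Gamma_d\Delta_d$.
Let $\cF=\bigoplus_d\cF_d$ be the $\cH$-module generated by all $\Gamma_d\Delta_d$
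under $\bullet$. Note that $\cH_0=R$.

\subsection{Realization via difference operators}\label{s4.2}

Fix $v$. For $\lambda\in\mathbb{N}^\Omega$, let $Z^\lambda$ be the family of size
$|\lambda|$ made up of the strings
$x_a,\,x_a+\hbar,\dots,x_a+(\lambda_a-1)\hbar$, where $a\in\Omega$. Consider the
non-zero rational function
\begin{displaymath}
c_\lambda=\frac{1}{\langle Z^\lambda,\varphi^\lambda\bx\rangle_0}
\prod_h\frac{[Z^\lambda_{h'},\bx_{h''}]_{\hbar-m_h}}
{[Z^\lambda_{h'},Z^\lambda_{h''}]_{\hbar-m_h}}.
\end{displaymath}
For $F\in U^{-1}\Gamma_d$ and $F'\in\Gamma_d$, define the operators
\begin{displaymath}
\Phi(F)=\sum_{\lambda\in\mathbb{N}^\Omega,\ |\lambda|=d}
F(Z^\lambda)\,c_\lambda\,\varphi^\lambda,\qquad
\Psi(F')=\Phi(F'/U)\circ\varphi^{-\one}\circ U(\bx).
\end{displaymath}
Explicitly, with
$U_\lambda=\prod_a\prod_{0\leq k<\lambda_a-1}U(x_a+k\hbar)$, we have
\begin{equation}\label{eq9}
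\Psi(F')_{\lambda-\one}
=\frac{F'(Z^\lambda)\,c_\lambda}{U_\lambda}\prod_{\lambda_b=0}U(x_b-\hbar)
=\frac{F'(Z^\lambda)\,c_\lambda}{U_\lambda\,\ell_\lambda}\;\ell_{\lambda-\one}.
\end{equation}

\begin{proposition}\label{realization}
\hfill
\begin{enumerate}[(a)]
\item We have $\Phi(F*F')=\Phi(F)\Phi(F')$ and $\Psi(F\bullet F')=\Phi(F)\Psi(F')$.
\item We have $\Phi(\cH_d)\subset A^{\theta_0\cdot d}$ and
$\Psi(\cF_d)\subset A^{\theta_0\cdot(d-v)}$.
\item For $\gamma\in\Gamma_v$, we have $\Psi(\gamma\Delta_v)=\pm\gamma$, where the
sign depends only on $v$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let us evaluate $F*F'$ at $Z^\lambda$. The factor
$\langle Z,Z'\rangle_{-\hbar}$ vanishes unless $Z$ meets every string in an initial
segment. So only the terms with $Z=Z^\mu$ and $Z'=\varphi^\mu Z^\nu$ survive, where
$\mu+\nu=\lambda$. The first identity in (a) therefore follows from
\begin{equation}\label{eq10}
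c_\mu\,\varphi^\mu(c_\nu)/c_{\mu+\nu}=\zeta(Z,Z').
\end{equation}
To check \eqref{eq10}, note that cancellation along strings gives, for a family $Y$,
\begin{displaymath}
[Y_i,\varphi^\mu\bx_j]_s\,[Y_i,Z^\mu_j]_s=[Y_i,\bx_j]_s\,[Y_i,Z^\mu_j]_{s-\hbar}.
\end{displaymath}
Hence the first factors of the functions $c$ contribute to the left hand side of
\eqref{eq10} the quotient
\begin{displaymath}
\frac{\langle Z,\varphi^{\mu+\nu}\bx\rangle_0}{\langle Z,\varphi^\mu\bx\rangle_0}
=\frac{\langle Z,Z'\rangle_{-\hbar}}{\langle Z,Z'\rangle_0}.
\end{displaymath}
With $s=\hbar-m_h$, the arrow $h$ contributes
\begin{displaymath}
\frac{[Z'_{h'},\varphi^\mu\bx_{h''}]_s}{[Z'_{h'},\bx_{h''}]_s}\,
[Z'_{h'},Z_{h''}]_s\,[Z_{h'},Z'_{h''}]_s
=[Z'_{h'},Z_{h''}]_{-m_h}\,[Z_{h'},Z'_{h''}]_{\hbar-m_h}.
\end{displaymath}
This proves \eqref{eq10}. The second identity in (a) follows from the first one,
because $(F\bullet F')/U=F*(F'/U)$.

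Next, $\Delta_d(Z^\lambda)=0$ if some $\lambda_a\geq2$. For $\lambda=\varepsilon_S$,
the definitions give $\Delta_d(\bx_S)c_\lambda=\pm\ell_\lambda$, with a sign
depending only on $d$ and $v$. Together with \eqref{eq9}, this shows that, for
$f\in\Gamma_d$,
\begin{equation}\label{eq11}
\begin{split}
\Phi(f\Delta_d)&=\pm\sum_{|\varepsilon_S|=d}
f(\bx_S)\,\ell_{\varepsilon_S}\,\varphi^{\varepsilon_S},\\
\Psi(f\Delta_d)&=\pm\sum_{|\varepsilon_S|=d}
f(\bx_S)\,\ell_{\varepsilon_S-\one}\,\varphi^{\varepsilon_S-\one}.
\end{split}
\end{equation}
Each of these operators lies in $\Gamma$ or is one of the generators
$E_\lambda(g)$. Now (b) follows from (a), and (c) is the case $d=v$ of
\eqref{eq11}.
\end{proof}

\subsection{Hilbert series}\label{s4.3}

We shift the gradings. A homogeneous $F$ gets degree $\deg F-\mathsf{a}(d)$ in
$\cH_d$, and degree $\deg F-\mathsf{a}(d)-w\cdot d$ in $\cF_d$. As $\zeta$ has degree
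$\mathsf{a}(d+d')-\mathsf{a}(d)-\mathsf{a}(d')$, this makes $\cH$ a graded algebra
and $\cF$ a graded module. We write $\ch$ for the Hilbert series over $\mathbb{C}$,
where $y$ records $d$ and $t$ records the degree. The coefficient of each $y^d$ is a
Laurent series in $t$. Inequalities between series are meant coefficientwise.

\begin{lemma}\label{series}
We have $\ch\cF\leq\ch R\cdot\Theta_w$ and $\ch\cH\geq\ch R\cdot\Theta_0$.
\end{lemma}

\begin{proof}
Fix $d$ and take $v=d$. A dominant $\lambda\in\mathbb{N}^\Omega$ with $|\lambda|=d$
is the same thing as a tuple of partitions of the numbers $d_i$. Let
$\Lambda_\lambda\subset\Lambda^{W_\lambda}$ consist of the polynomials which involve
no $x_b$ with $\lambda_b=0$. Then $\ch\Lambda_\lambda=\ch R\cdot p_\lambda(t)$.

Put $g_\lambda=\ell_\lambda/c_\lambda$. If $\lambda_b=0$ and $b$ has colour $i$, then
the factors involving $x_b$ in $\ell_\lambda$ and in $c_\lambda$ both multiply to
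\begin{displaymath}
\pm\frac{1}{[Z^\lambda_i,\{x_b\}]_0}
\prod_{h\,:\,h''=i}[Z^\lambda_{h'},\{x_b\}]_{\hbar-m_h}.
\end{displaymath}
So $g_\lambda$ does not involve $x_b$. From
$\max(\lambda_a-\lambda_b,0)=\lambda_a-\min(\lambda_a,\lambda_b)$, we get
$\deg\ell_\lambda=\mathsf{a}(d)-d\cdot d+\delta(\lambda)$. Since
$\deg c_\lambda=-d\cdot d$, we obtain
\begin{equation}\label{eq12}
\deg g_\lambda=\mathsf{a}(d)+\delta(\lambda),\qquad
\deg U_\lambda=w\cdot d-\sum_iw_i\len(\lambda^i).
\end{equation}

Let $\Gamma_d^{\leq\lambda}$ be the space of all $F\in\Gamma_d$ such that
$F(Z^\mu)=0$ for every dominant $\mu>\lambda$ with $|\mu|=d$. These spaces form a
finite filtration of $\Gamma_d$. The smallest $\lambda$ is $\one$, and
$Z^{\one}=\bx$. Hence $F\mapsto F(Z^\lambda)$ embeds the layer indexed by $\lambda$
into $\Lambda$, for every $\lambda$. We estimate the layers of the induced
filtrations of $\cF_d$ and $\cH_d$.

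Let $F\in\cF_d\cap\Gamma_d^{\leq\lambda}$. By Proposition~\ref{realization}, we have
$\Psi(F)\in A$, and no element of its support exceeds $\lambda-\one$.
Lemma~\ref{leading} and \eqref{eq9} give $F(Z^\lambda)=fg_\lambda U_\lambda$, with
$f\in\Lambda^{W_\lambda}$. None of $F(Z^\lambda)$, $g_\lambda$ and $U_\lambda$
involves a variable $x_b$ with $\lambda_b=0$, so $f\in\Lambda_\lambda$. In view of
\eqref{eq12}, this proves the first inequality.

Now let $\varepsilon_{S_1},\dots,\varepsilon_{S_p}$ be the levels of $\lambda$, where
$S_1\supset\dots\supset S_p$. Consider
$F=(f_1\Delta)*\dots*(f_p\Delta)\in\cH_d$, where the $k$-th factor belongs to
$\Gamma_{|\varepsilon_{S_k}|}$. By Proposition~\ref{realization}(a), \eqref{eq11} and
\eqref{eq4}, we have $F\in\Gamma_d^{\leq\lambda}$ and
\begin{displaymath}
F(Z^\lambda)=\pm g_\lambda\prod_kf_k\big(\bx_{S_k}+(k-1)\hbar\big).
\end{displaymath}
The products over $k$ span a subring of $\Lambda_\lambda$. It contains the power sums
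of each colour in each $\bx_{S_k}$, and so equals $\Lambda_\lambda$. In view of
\eqref{eq12}, this proves the second inequality.
\end{proof}

\subsection{A basis of $\cF$}\label{s4.4}

For each $v$, choose homogeneous elements $\gamma_{v,k}\in\Gamma_v$ whose images form
a basis of $H^*(\fM_{\theta_0}(v,w))$. Then the $\kappa(\gamma_{v,k})$ form an
$R$-basis of the equivariant cohomology.

\begin{proposition}\label{free}
The $\cH$-module $\cF$ is free with basis $\{\gamma_{v,k}\Delta_v\}_{v,k}$.
\end{proposition}

\begin{proof}
We first prove linear independence. Suppose that
\begin{equation}\label{eq13}
\sum_{e\leq v}\sum_kF_{e,k}\bullet(\gamma_{v-e,k}\Delta_{v-e})=0,
\end{equation}
where the $F_{e,k}\in\Gamma_e$ are not all zero. Choose $d$ minimal such that some
$F_{d,k}$ is non-zero. Split the variables as $\bx=Y\sqcup X$, where $Y$ has size $d$.
Multiply \eqref{eq13} by the polynomial $D$ which is the product of
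$\langle Y,X\rangle_0$ and of all roots in the variables $Y$.

The terms of \eqref{eq13} are indexed by decompositions with $Z=Y^1\sqcup X^1$ and
$Z'=Y^2\sqcup X^2$, where $Y=Y^1\sqcup Y^2$ and $X=X^1\sqcup X^2$. After
multiplication by $D$, the only denominator left in such a term is
$\langle X^1,X^2\rangle_0$. Fix $Y^1$ and sum over all $X^1$ of a given non-zero size.
By \eqref{eq8}, applied to the variables $X$, the result is a polynomial in $Y$ with
coefficients in $J_{v-d}$. If $X^1$ is empty, then the minimality of $d$ forces
$Y^1=Y$. Therefore, in the ring $(\Gamma_{v-d}/J_{v-d})[Y]$, we have
\begin{displaymath}
D\,U(Y)\,\zeta(Y,X)\cdot\sum_kF_{d,k}(Y)\,\gamma_{v-d,k}\Delta_{v-d}=0.
\end{displaymath}
As a polynomial in $Y$, the factor $D\,U(Y)\zeta(Y,X)$ has lexicographically leading
coefficient $\pm1$. It is thus not a zero divisor, and the sum over $k$ vanishes. Take
in this sum the coefficient of any monomial in $Y$. We get
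$\sum_kr_k\gamma_{v-d,k}\Delta_{v-d}\in J_{v-d}$, with $r_k\in R$.
Proposition~\ref{functional} gives $\sum_kr_k\kappa(\gamma_{v-d,k})=0$, so all $r_k$
are zero. Hence all $F_{d,k}$ are zero, a contradiction.

Let $\cF'\subset\cF$ be the free submodule generated by our elements. The shifted
degree of $\gamma_{v,k}\Delta_v$ is
$\deg\gamma_{v,k}+v\cdot v-\mathsf{a}(v)-w\cdot v$. By \eqref{hausel} and
Lemma~\ref{series},
\begin{displaymath}
\ch\cF'=\ch\cH\cdot\frac{\Theta_w}{\Theta_0}\geq\ch R\cdot\Theta_w\geq\ch\cF.
\end{displaymath}
Here we use that $\Theta_w/\Theta_0$ has non-negative coefficients. We conclude that
$\cF'=\cF$.
\end{proof}

\subsection{The main result}\label{s4.5}

\begin{theorem}\label{main}
For any finite quiver, any $v,w\in\mathbb{N}^I$ and any generic $\theta$, the maps
$\Gamma\to B_\theta$ and $\kappa:\Gamma\to H^*_T(\fM_\theta(v,w))$ are surjective and
have the same kernel. Consequently,
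\begin{displaymath}
B_\theta\cong H^*_T(\fM_\theta(v,w))
\end{displaymath}
as graded $\Gamma$-algebras. In particular, $B_\theta$ is a free $R$-module of finite
rank.
\end{theorem}

\begin{proof}
{\bf Step~1.} By \eqref{eq5} and Proposition~\ref{lower}, we have surjections
$\Gamma\to B_\theta\to H^*_T(\fM_\theta)$. The last term is a free $R$-module whose
rank $b$ does not depend on $\theta$. A surjective endomorphism of $R^b$ is bijective.
So it is enough to show that $B_\theta$ is generated over $R$ by $b$ elements.

{\bf Step~2.} Let $\theta=\theta_0$ and $\gamma\in\Gamma$. By
Proposition~\ref{free}, there are $r_k\in R$ such that
\begin{displaymath}
\Big(\gamma-\sum_{k=1}^br_k\gamma_{v,k}\Big)\Delta_v
\in\sum_{d\neq0}\cH_d\bullet\cF_{v-d}.
\end{displaymath}
Applying $\Psi$ and using Proposition~\ref{realization}, we obtain
\begin{displaymath}
\gamma-\sum_{k=1}^br_k\gamma_{v,k}
\in\sum_{d\neq0}\Phi(\cH_d)\Psi(\cF_{v-d})\subset\mathfrak{b}.
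\end{displaymath}
Hence the $\gamma_{v,k}$ generate $B_{\theta_0}$ over $R$.

{\bf Step~3.} Let $\theta$ be any generic vector. The algebra
$A/R_+A=\mathbb{C}[\fM_C]$ is commutative. Therefore $B_\theta/R_+B_\theta$ is its
quotient by the ideal generated by all elements of non-zero $\theta$-degree. This
ideal is generated by the images of the $\cE_\lambda$, for all dominant elementary
$\lambda$, and so does not depend on $\theta$. By Step~2, we get
$\dim B_\theta/R_+B_\theta\leq b$. The ideal $\Gamma\cap\mathfrak{b}$ is homogeneous
for the polynomial degree, so $B_\theta$ is non-negatively graded. The graded
Nakayama lemma completes the proof.
\end{proof}

The formation of $B_\theta$ commutes with passing to quotients of $R$. So
Theorem~\ref{main} remains true after any specialization of the parameters. The
quotient described in Step~3 is, by definition, the ring of functions on the fixed
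point scheme $\fM_C^{\theta}$. We obtain Hikita's conjecture.

\begin{corollary}\label{hikita}
There is an isomorphism of graded algebras
$H^*(\fM_\theta(v,w))\cong\mathbb{C}[\fM_C^{\theta}]$. In particular, $\fM_C$ has a
fixed point if and only if $\fM_\theta(v,w)$ is non-empty.
\end{corollary}

For orthogonal Gelfand-Zeitlin algebras, it is shown in \cite{EMV} that every
character of $\Gamma$ occurs in some module. Theorem~\ref{main} tells us, for any
quiver, which characters occur on extremal vectors.

\begin{corollary}\label{extremal}
Let $\psi:\Gamma\to\mathbb{C}$ be a character. The following conditions are
equivalent.
\begin{enumerate}[(a)]
\item Some $A$-module contains a non-zero vector which is annihilated by all $A^{-n}$
with $n>0$, and on which $\Gamma$ acts via $\psi$.
\item The character $\psi$ factors through the Kirwan map.
\end{enumerate}
\end{corollary}

\begin{proof}
A vector as in (a) is annihilated by $\Gamma\cap\mathfrak{b}=\ker\kappa$. Conversely,
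if (b) holds, then $\psi$ defines a one-dimensional $B$-module $\mathbb{C}_\psi$. The
quotient $A/\sum_{n>0}AA^{-n}$ is a graded $(A,B)$-bimodule with degree zero component
$B$. Its tensor product with $\mathbb{C}_\psi$ over $B$ is a module as in (a).
\end{proof}

\begin{thebibliography}{KTWWY2}

\bibitem[BFN1]{BFN1} A.~Braverman, M.~Finkelberg, H.~Nakajima. Towards a mathematical
definition of Coulomb branches of $3$-dimensional $\mathcal{N}=4$ gauge theories, II.
Adv. Theor. Math. Phys. {\bf 22} (2018).

\bibitem[BFN2]{BFN2} A.~Braverman, M.~Finkelberg, H.~Nakajima. Coulomb branches of
$3d$ $\mathcal{N}=4$ quiver gauge theories and slices in the affine Grassmannian.
Adv. Theor. Math. Phys. {\bf 23} (2019).

\bibitem[Da]{Da} B.~Davison. The integrality conjecture and the cohomology of
preprojective stacks. J. Reine Angew. Math. {\bf 804} (2023).

\bibitem[DK]{DK} I.~Dumanski, V.~Krylov. K-theoretic Hikita conjecture for quiver
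gauge theories. Preprint, 2025.

\bibitem[EMV]{EMV} N.~Early, V.~Mazorchuk, E.~Vishnyakova. Canonical Gelfand-Zeitlin
modules over orthogonal Gelfand-Zeitlin algebras. Int. Math. Res. Not. (2020).

\bibitem[FHHSY]{FHHSY} B.~Feigin, K.~Hashizume, A.~Hoshino, J.~Shiraishi, S.~Yanagida.
A commutative algebra on degenerate $\mathbb{CP}^1$ and Macdonald polynomials.
J. Math. Phys. {\bf 50} (2009).

\bibitem[FT]{FT} M.~Finkelberg, A.~Tsymbaliuk. Shifted quantum affine algebras:
integral forms in type $A$. Arnold Math. J. {\bf 5} (2019).

\bibitem[Fr]{Fr} H.~Franzen. On cohomology rings of non-commutative Hilbert schemes
and CoHa-modules. Math. Res. Lett. {\bf 23} (2016).

\bibitem[Har]{Har} J.~Hartwig. Principal Galois orders and Gelfand-Zeitlin modules.
Adv. Math. {\bf 359} (2020).

\bibitem[Ha1]{Ha1} T.~Hausel. Betti numbers of holomorphic symplectic quotients via
arithmetic Fourier transform. Proc. Natl. Acad. Sci. USA {\bf 103} (2006).

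\bibitem[Ha2]{Ha2} T.~Hausel. Kac's conjecture from Nakajima quiver varieties.
Invent. Math. {\bf 181} (2010).

\bibitem[Hi]{Hi} T.~Hikita. An algebro-geometric realization of the cohomology ring
of Hilbert scheme of points in the affine plane. Int. Math. Res. Not. (2017).

\bibitem[HKM]{HKM} D.~K.~Hoang, V.~Krylov, D.~Matvieievskyi. Around Hikita-Nakajima
conjecture for nilpotent orbits and parabolic Slodowy varieties. Preprint, 2024.

\bibitem[JN]{JN} S.~Jindal, A.~Negu\c{t}. The loop-nilpotent cohomological Hall
algebra. Preprint.

\bibitem[Ka]{Ka} J.~Kamnitzer. Symplectic resolutions, symplectic duality, and Coulomb
branches. Bull. Lond. Math. Soc. {\bf 54} (2022).

\bibitem[KTWWY1]{KTWWY1} J.~Kamnitzer, P.~Tingley, B.~Webster, A.~Weekes, O.~Yacobi.
Highest weights for truncated shifted Yangians and product monomial crystals.
J. Comb. Algebra {\bf 3} (2019).

\bibitem[KTWWY2]{KTWWY2} J.~Kamnitzer, P.~Tingley, B.~Webster, A.~Weekes, O.~Yacobi.
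On category $\mathcal{O}$ for affine Grassmannian slices and categorified tensor
products. Proc. Lond. Math. Soc. {\bf 119} (2019).

\bibitem[KoSo]{KoSo} M.~Kontsevich, Y.~Soibelman. Cohomological Hall algebra,
exponential Hodge structures and motivic Donaldson-Thomas invariants.
Commun. Number Theory Phys. {\bf 5} (2011).

\bibitem[KS]{KS} V.~Krylov, P.~Shlykov. Hikita-Nakajima conjecture for the Gieseker
variety. Preprint, 2022.

\bibitem[MN]{MN} K.~McGerty, T.~Nevins. Kirwan surjectivity for quiver varieties.
Invent. Math. {\bf 212} (2018).

\bibitem[Na1]{Na1} H.~Nakajima. Instantons on ALE spaces, quiver varieties, and
Kac-Moody algebras. Duke Math. J. {\bf 76} (1994).

\bibitem[Na2]{Na2} H.~Nakajima. Quiver varieties and Kac-Moody algebras.
Duke Math. J. {\bf 91} (1998).

\bibitem[Ne]{Ne} A.~Negu\c{t}. The shuffle algebra revisited.
Int. Math. Res. Not. (2014).

\bibitem[SV]{SV} O.~Schiffmann, E.~Vasserot. On cohomological Hall algebras of
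quivers: generators. J. Reine Angew. Math. {\bf 760} (2020).

\bibitem[Web]{Web} B.~Webster. Gelfand-Tsetlin modules in the Coulomb context.
arXiv:1904.05415.

\bibitem[Wee]{Wee} A.~Weekes. Generators for Coulomb branches of quiver gauge
theories. Preprint, 2019.

\bibitem[Wy]{Wy} D.~Wyss. Motivic classes of Nakajima quiver varieties.
Int. Math. Res. Not. (2017).

\end{thebibliography}

\end{document}
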